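# The bilinear Hilbert transform and the bilinear maximal function are bounded for all $r>1/2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix a real $\alpha\ne0,1$. The maximally truncated bilinear Hilbert transform and the bilinear maximal function are
$$H^*_\alpha(f,g)(x)=\sup_{0<t_1<t_2}\Big|\int_{t_1<|t|<t_2}f(x-\alpha t)g(x-t)\frac{dt}t\Big|,$$
$$M_\alpha(f,g)(x)=\sup_{s>0}\frac1{2s}\int_{-s}^s|f(x-\alpha t)g(x-t)|\,dt.$$
We consider bounds $L^p\times L^q\to L^r$ with $1/r=1/p+1/q$.

**Previous results.** Lacey and Thiele [LT] proved that the bilinear Hilbert transform is bounded for $p,q>1$ and $2/3<r<\infty$. Lacey extended this to the maximal operators.

**Theorem A** ([L, Theorems 1.1 and 1.5]). *$H^*_\alpha$ and $M_\alpha$ are bounded for $1<p,q\le\infty$ and $2/3<r<\infty$.*

At $r=2/3$, estimates with logarithmic corrections are due to Bilyk–Grafakos [BG] and Di Plinio–Thiele [DT]. The recent preprint [W] gives weak $L^{2/3}$ bounds for the bilinear Hilbert transform. In the other direction, [E] shows that restricted weak type $(1,1,1/2)$ fails.

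Boundedness for $1/2<r\le2/3$ has been open since [LT] and [L]. To my knowledge, no bound with $r<2/3$ was known. The usual model sums are unbounded in that range [L, Theorem 2.14]. We settle the problem.

**Theorem 1.** *$H^*_\alpha$ and $M_\alpha$ map $L^p(\mathbb R)\times L^q(\mathbb R)$ boundedly to $L^r(\mathbb R)$ whenever $1<p,q\le\infty$ and $r<\infty$. In particular, so does the bilinear Hilbert transform.*

This is the full strong-type range for $p,q\ge1$ and $r<\infty$. To see failure at $p=1$, let $f$ tend to a point mass and take $g=|x|^{-1/q}1_{1<|x|<N}$. The case $q=1$ is symmetric.

**Corollary.** *Let $T$ be an invertible measure-preserving map of a probability space, and let $a\ne b$ be nonzero integers. For $f\in L^p$ and $g\in L^q$ with $p,q>1$, the averages $\frac1N\sum_{n=1}^Nf(T^{an}x)g(T^{bn}x)$ converge almost everywhere.*

Indeed, Bourgain [B] proved this for bounded functions. Theorem 1, applied to step functions, and Calderón transference give the maximal inequality that extends it.

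**Method.** The starting point is the difference-projection principle, as used by Cen [Ce] following [KS, GK, IPS]. If the pushforward of a kernel under $(y,z)\mapsto y-z$ has bounded density, then one scale maps $L^1\times L^1$ to $L^1$, and localization to cubes gives the exponent $1/2$.

We localize to Bohr sets instead of cubes. For a pair of Bohr-like sets, the scales split into polylogarithmically many blocks, and each block obeys essentially the single-scale bound (Proposition 8). The localization uses the exact linear relation between the three variables. General model sums lack this relation, so Lacey's counterexample does not apply.

The additive combinatorics comes from Kelley–Meka [KM] (see also [BS, KLM]), Croot–Sisask [CS], Sanders [S] and Schoen–Sisask [SS]. The tree selection is that of [LT, MTT]. Lemma 4 refines the maximal Bessel inequalities of [L, DTT].

Constants depend only on $\alpha$ unless indicated. We write $e(x)=e^{2\pi ix}$, and $DI$ is the concentric dilate of an interval $I$.

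## 2. Reduction to one estimate

Put $c_1=1/(1-\alpha)$, $c_2=1-c_1$ and $c_3=-1$. Put $(d_1,d_2,d_3)=C_0(c_2,-c_1,0)$, with $C_0$ so large that $|d_i-d_j|\ge4$ for $i\ne j$.

Choose $\varphi$ such that $\hat\varphi\ge0$ is even, positive at $0$ and supported in a sufficiently small interval. Taking $\hat\varphi$ in a Gevrey class, we may assume $|\varphi|+|\varphi'|\lesssim e^{-2|x|^{1/2}}$. Define
$$K(v)=e(-C_0c_1c_2v)\int\varphi(w+c_2v)\varphi(w-c_1v)\varphi(w)\,dw,\qquad K_t=t^{-1}K(\cdot/t).$$
Then $K$ is Schwartz, and $\hat K\ge0$ is nonzero and compactly supported on one side of $0$. Let
$$\mathcal B_t(f,g)(x)=\int f(x+c_2v)g(x-c_1v)K_t(v)\,dv,\qquad \mathcal B^*=\sup_{t_1<t_2}\Big|\int_{t_1}^{t_2}\mathcal B_t\frac{dt}t\Big|.$$

The kernel $K^\flat(v)=\int_1^\infty K_t(v)\,dt/t=v^{-1}\int_0^vK$ differs from $cv^{-1}1_{|v|>1}$ by a bounded, rapidly decreasing function, where $c=\int_0^\infty K\ne0$. Also
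$$\int_0^1\lambda\operatorname{Re}K^\flat(\lambda v)\,d\lambda=\int\hat K(\xi)\frac{1-\cos2\pi\xi v}{(2\pi\xi v)^2}\,d\xi$$
is nonnegative, and positive near $v=0$. So for bounded functions with supports of finite measure,
$$\mathcal B^*\lesssim H^*_\alpha+M_\alpha,\qquad H^*_\alpha\lesssim\mathcal B^*+M_\alpha,\qquad M_\alpha(f,g)\lesssim\mathcal B^*(|f|,|g|).\tag{2.1}$$

For a parameter $\vartheta\in[1,2]$, in which all estimates will be uniform, set
$$\Lambda_k(f,g,h)=\int\mathcal B_{\vartheta2^k}(f,g)\,h=\iint f(y)g(z)h(c_1y+c_2z)K_{\vartheta2^k}(y-z)\,dy\,dz.$$
The index $k$ ranges over a finite set $\mathcal K\subset\mathbb Z$.

A **family** is a sequence $u_k=u1_{\{\kappa\le k\}}$, $k\in\mathcal K$. Here $\kappa:\mathbb R\to\mathbb Z$ is measurable, $|u|\le1$, and $u$ has support of finite measure. We always take $u=u_{\max\mathcal K}$.

**Proposition 2.** *Let $\epsilon>0$ and $0<|F|,|G|\le1=|E|$. There is $E'\subset E$, independent of $\vartheta$, with $|E'|\ge1/2$ and*
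$$\Big|\sum_k\Lambda_k(f,g,h_k)\Big|\lesssim_\epsilon(|F||G|)^{1-\epsilon}$$
*for all $|f|\le1_F$, $|g|\le1_G$ and all families $h$ supported in $E'$. The constant is independent of $\mathcal K$.*

*Proof of Theorem 1.* By Theorem A, we may assume $p,q<\infty$. Linearize $\mathcal B^*$ with measurable $t_1(x)<t_2(x)$ taking finitely many values. The resulting bilinear operator is
$$\mathcal B=\int_1^2\sum_{k\in\mathcal K}\big(1_{t_1\le\vartheta2^k}-1_{t_2\le\vartheta2^k}\big)\mathcal B_{\vartheta2^k}\frac{d\vartheta}\vartheta$$
for a suitable $\mathcal K$.

By scaling, restricted weak type $(p,q,r)$ follows if every $E$ of measure $1$ has a subset $E'$ of measure at least $1/2$ with
$$\Big|\int_{E'}\mathcal B(1_F,1_G)\Big|\lesssim_{p,q}|F|^{1/p}|G|^{1/q}.$$
If $|F|,|G|\le1$, use Proposition 2. If $|G|>1$, use (2.1), Chebyshev's inequality and Theorem A with exponents $(p,\max(q,3))$. The case $|F|>1$ is symmetric.

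So restricted weak type holds for all $1<p,q<\infty$. Multilinear Marcinkiewicz interpolation [J, GK] gives strong type in the same open range, uniformly in the linearization. Now use (2.1), approximation by simple functions and Fatou's lemma. ∎

## 3. A time-frequency estimate

A family $u$ has **density $m$** if $\int_I|u_k|^2\le m|I|$ whenever $k\in\mathcal K$ and $|I|=2^k$. It has **restriction constant $\Gamma$ at precision $N$** if
$$\int_{I\cap\{u_k\ne0\}}|g|^2\le\Gamma n^{1/2}\|g\|_2^2$$
whenever $k\in\mathcal K$, $2^k/N\le|I|\le2^k$, $1\le n\le N$ and $|\operatorname{supp}\hat g|\le n/|I|$.

**Proposition 3.** *There is a constant $C_*$ such that the following hold for families $a,b,h$ with $L^2$ norms $O(1)$.*

*(i) If $a$ or $b$ has density $m$, then $|\sum_k\Lambda_k(a_k,b_k,h_k)|\lesssim m^{1/18}$.*

*(ii) Let $0<\delta<1/2$. Suppose each $u\in\{a,b\}$ has density $m_u\ge\|u\|_2^2$, and restriction constant $\Gamma_u$ at precision $\delta^{-C_*}$. Then*
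$$\Big|\sum_k\Lambda_k(a_k,b_k,h_k)\Big|\lesssim\log^C(1/\delta)\,(\Gamma_am_a\Gamma_bm_b)^{1/2}\|h\|_2+\delta^{1/6}.$$

### 3.1. Tiles and forests

For $t=\vartheta2^k$ let $\phi^j_{w,\eta}(y)=t^{-1/2}\varphi((y-w)/t)\,e(c_j(\eta+d_j/t)y)$. Then
$$\Lambda_k(f_1,f_2,f_3)=t^{-1/2}\iint\prod_{j=1}^3\langle f_j,\phi^j_{w,\eta}\rangle\,dw\,d\eta,$$
because integration in $\eta$ imposes $x=c_1y+c_2z$ and integration in $w$ produces $K$.

Let $\Delta=10+10\max|d_j|$. The double integral is $\Delta$ times the average, over $\omega,\omega'\in[0,1)$, of the sums over $w\in2^k(\mathbb Z+\omega)$ and $\eta\in\Delta2^{-k}(\mathbb Z+\omega')$. Fix $\omega,\omega'$.

A *tile* $s$ is such a triple $(k_s,w_s,\eta_s)$. Let $I_s\ni w_s$ be the dyadic interval of length $2^{k_s}$, and let $\eta^j_s=\eta_s+d_j/(\vartheta|I_s|)$. The packet $\phi^j_s$ has Fourier support in $c_j\{\xi:|\xi-\eta^j_s|\le1/(10|I_s|)\}$.

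Put $(u^1,u^2,u^3)=(a,b,h)$ and $\zeta^j_s=\langle u^j_{k_s},\phi^j_s\rangle$. It suffices to bound
$$\Sigma=\sum_s|I_s|^{-1/2}|\zeta^1_s\zeta^2_s\zeta^3_s|$$
over finite sets of tiles in which distinct lengths differ by a factor of at least $100\Delta$.

A *top* is a pair $(I,\xi)$ with $I$ dyadic and $\xi\in\mathbb R$. A tile is *below* it if $I_s\subset I$ and $|\xi-\eta_s|\le\Delta/(3|I_s|)$. Such a tile is determined by $I_s$. Let $T_j^\pm(I,\xi)$ consist of the tiles below the top with $\pm(\xi-\eta^j_s)\ge1/|I_s|$. For a collection of tiles define
$$\operatorname{size}_j^2=\sup_{I,\xi,\pm}\frac1{|I|}\sum_{s\in T_j^\pm(I,\xi)}|\zeta^j_s|^2.$$
Then $|\zeta^j_s|\le|I_s|^{1/2}\operatorname{size}_j$. A tile below a top lies in $T_j^+\cup T_j^-$ for at least two indices $j$. By Cauchy–Schwarz, the tiles below one top therefore contribute $O(|I|\prod_j\operatorname{size}_j)$ to $\Sigma$.

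Fix $j$, drop it from the notation, and suppose the size is at most $\lambda$. Among the tops with $\sum_{T^+}|\zeta_s|^2\ge\lambda^2|I|/4$, choose one, $(I_T,\xi_T)$, with least $\xi$. Record the *tree* $T=T^+(I_T,\xi_T)$, remove all tiles below the top, and repeat. Then do the same with $T^-$ and greatest $\xi$. The remaining tiles have size at most $\lambda/2$.

A *$\lambda$-forest* $\mathcal F$ is a nonempty set of recorded trees of one sign. Put $|\mathcal F|=\sum_{T\in\mathcal F}|I_T|$. We claim that for $|\theta_s|\le1$,
$$\Big\|\sum_{T\in\mathcal F}\sum_{s\in T}\theta_s\zeta_s\phi_s\Big\|_2^2\lesssim\lambda^2|\mathcal F|.\tag{3.1}$$

Take the sign $+$, and let $\omega_s=\{\xi:|\xi-\eta_s^j|\le1/(4|I_s|)\}$. Suppose $s\in T$, $s'\in T'$, $|I_{s'}|<|I_s|$ and $\omega_s\cap\omega_{s'}\ne\emptyset$. Then $|\xi_T-\eta^j_{s'}|<1/|I_{s'}|$. So $\xi_T<\xi_{T'}$, and $T$ was chosen first. Since $s'$ was not removed at that time, $I_{s'}\cap I_T=\emptyset$.

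Fix $s\in T$. Every shorter tile $s'$ with $\langle\phi_s,\phi_{s'}\rangle\ne0$ has $\eta^j_s\in\omega_{s'}$. By the preceding paragraph, these $I_{s'}$ are pairwise disjoint and lie outside $I_T$. Their contribution to the expanded square in (3.1) is
$$\lesssim\lambda^2\int_{\mathbb R\setminus I_T}(1+\operatorname{dist}(y,I_s)/|I_s|)^{-10}\,dy.$$
The sum over $s\in T$ is $O(\lambda^2|I_T|)$. Pairs of equal length contribute $O(\sum|\zeta_s|^2)$ by Schur's test. This proves (3.1).

Run the selection for decreasing $\lambda\in2^{\mathbb Z}$, separately for each $j$. Let $N_j(\lambda)$ be the total length of the tops chosen at level $\lambda$. Then
$$\Sigma\lesssim\sum_{\lambda_1,\lambda_2,\lambda_3}\lambda_1\lambda_2\lambda_3\min_jN_j(\lambda_j).\tag{3.2}$$

### 3.2. Counting trees

**Lemma 4.** *Let $\mathcal F$ be a $\lambda$-forest for a family $u$, with $\sum_{I_T\subset I}|I_T|\le n|I|$ for all dyadic $I$. Let $k_0$ be its largest tile scale, and let $Z=C+n+\lambda+\lambda^{-1}$ with $C$ large. For some $D\lesssim\log^2Z$ and $U=\bigcup_T2DI_T$,*
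$$\lambda^2|\mathcal F|\lesssim(\log Z)^C\,Y\int_U|u_{k_0}|^2\tag{3.3}$$
*holds with $Y=1$. If $u$ has restriction constant $\Gamma$ at precision $Z^{200}$, it also holds with $Y=\Gamma n^{1/2}$.*

*Proof.* **Step 1: pruning.** The set $X=\bigcup_{i\ge0}\{\sum_T1_{3\cdot2^iI_T}>12\cdot4^in\}$ has measure at most $|\mathcal F|/(2n)$. Discard the trees with $I_T\subset X$. This loses at most half of $|\mathcal F|$.

If a point lies in several remaining intervals $2^iI_T$, the shortest such $I_T$ is contained in all their triples and is not contained in $X$. Hence now
$$\sum_T1_{2^iI_T}\le12\cdot4^in\qquad(i\ge0).\tag{3.4}$$

**Step 2: step-function packets.** For $s\in T$ write $\phi_s=e(c_j\xi_Ty)\psi_s$. Then $\int\psi_s=0$ and
$$|\psi_s|+|I_s||\psi_s'|\lesssim|I_s|^{-1/2}\exp\big(-(\operatorname{dist}(y,I_s)/|I_s|)^{1/2}\big).$$
Take powers of two $N\approx Z^{100}$ and $D=2^{i_0}\approx C\log^2Z$. In one of the three standard shifted dyadic grids, an interval $\tilde I_s$ of length $2D|I_s|$ contains $DI_s$.

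Let $\psi_{s,i}$ be $\psi_s$ minus its mean on $2^iI_s$, restricted to $2^iI_s$. Let $\psi^0_s$ be the conditional expectation of $\psi_{s,i_0}$ on the intervals of length $|I_s|/N$ in the grid of $\tilde I_s$. It has integral zero and is supported in $\tilde I_s\cap2DI_s$.

Telescoping gives $\psi_s-\psi^0_s=\sum_{i>i_0}e_{s,i}$, where $\psi_{s,i_0}-\psi_s^0$ is included in the first term. Each $e_{s,i}$ has integral zero, support in $2^iI_s$, total variation $O(|I_s|^{-1/2})$, and
$$\|e_{s,i}\|_\infty\lesssim Z^{-90}2^{-10i}|I_s|^{-1/2}.$$

Let $\mathbb D_l$ be the dyadic martingale difference at length $2^l$. Then
$$\|\mathbb D_le_{s,i}\|_2\lesssim Z^{-45}2^{-4i}2^{-|l-k_s|/2}.$$
For $l\le k_s$, combine the supremum bound with $\|\mathbb D_le\|_1\lesssim2^l\operatorname{Var}e$. For $l>k_s$, use $\|\mathbb D_le\|_2\lesssim2^{-l/2}\|e\|_1$.

For fixed $T$, $l$ and $k_s$, these functions overlap $O(2^i)$ times. When $l>k_s$, this is because $\mathbb D_le_{s,i}=0$ unless $2^iI_s$ meets $2^{l-1}\mathbb Z$. Apply Doob's inequality for each value of $l-k_s$ and sum. The function
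$$E_{T,i}=\sup_k\Big|\sum_{s\in T,\ k_s\ge k}\theta_s\zeta_se_{s,i}\Big|\qquad(|\theta_s|\le1)$$
then satisfies $\|E_{T,i}\|_2\lesssim Z^{-45}2^{-3i}\lambda|I_T|^{1/2}$. It is supported in $2^iI_T$. So, using (3.4) for the second bound,
$$\Big\|\sum_{T,i}E_{T,i}\Big\|_1\lesssim Z^{-44}\lambda^2|\mathcal F|,\qquad\Big\|\sum_{T,i}E_{T,i}\Big\|_2^2\lesssim\lambda^2|\mathcal F|.\tag{3.5}$$
In particular, (3.1) holds for $\phi^0_s=e(c_j\xi_Ty)\psi^0_s$, both for $\mathcal F$ and for each single tree.

We have
$$\frac{\lambda^2|\mathcal F|}4\le\sum_s|\zeta_s|^2=\int u_{k_0}(y)\,\overline{\sum_{k_s\ge\kappa(y)}\zeta_s\phi_s(y)}\,dy.$$
Replace $\phi_s$ by $\phi_s^0$, absorbing the error by (3.5). Split the tiles into $O(\log Z)$ classes according to their grid and to $k_s$ modulo $\log_2(2DN)$. For one class,
$$\lambda^2|\mathcal F|\lesssim\log Z\int|u_{k_0}|\,|W_\kappa|,\tag{3.6}$$
where, summing only over that class,
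$$W_k=\sum_Te(c_j\xi_Ty)M_{T,k},\qquad M_{T,k}=\sum_{s\in T,\ k_s\ge k}\zeta_s\psi^0_s.$$

**Step 3: stopping times.** Let $k$ decrease through the scales of the class. Let $\mathcal G_k$ be generated by the grid intervals of length $2^k/N$. Each $\tilde I_s$ lies in one atom of the preceding $\sigma$-algebra. So $M_k=(M_{T,k})_T$ is an $\ell^2$-valued martingale with these properties:

- It is supported in $U$, and $|U|\le2D|\mathcal F|$.
- It satisfies $\int\|M_k\|^2\lesssim\lambda^2|\mathcal F|$.
- At each point, at most $n'=48D^2n\le Z^2$ coordinates are ever nonzero.
- Its increments have norm $O(\sqrt{n'}D\lambda)\le Z^3$.

Put $\sigma_0=\infty$ and $M_\infty=0$. Let $\sigma_{i+1}$ be the largest $k<\sigma_i$ with $\|M_k-M_{\sigma_i}\|>Z^{-5}$, or $-\infty$ if there is none. By orthogonality, the number $\mathcal N(y)$ of finite $\sigma_i$ satisfies $\int\mathcal N\lesssim Z^{10}\lambda^2|\mathcal F|$.

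Let $\sigma(y)$ be the last $\sigma_i\ge\kappa(y)$. Then $|W_\kappa-W_\sigma|\le Z^{-4}1_U$. Take a power of two $N_1\approx Z^{20}$. Cauchy–Schwarz and Doob's inequality give
$$\int_{\{\mathcal N>N_1\}}|W_\sigma|\lesssim Z^{-4}\lambda^2|\mathcal F|.$$
Both errors can be absorbed in (3.6).

For a dyadic integer interval $J=(i,i']\subset(0,N_1]$, put $W_J=W_{\sigma_{i'}}-W_{\sigma_i}$ and $X_J=\{u\ne0,\ \kappa\le\sigma_{i'}\}$. Where $\mathcal N\le N_1$, the function $W_\sigma$ is a sum of $O(\log Z)$ terms $W_J$ with $\kappa\le\sigma_{i'}$. Hence
$$\lambda^2|\mathcal F|\lesssim\log^2Z\ \|u_{k_0}\|_{L^2(U)}\Big(\sum_J\int_{X_J}|W_J|^2\Big)^{1/2}.\tag{3.7}$$

The condition $\sigma_{i'}\le k_s<\sigma_i$ depends only on earlier times, so it holds either on all of $\tilde I_s$ or nowhere on it. Thus $W_J$ is a sum of terms $\zeta_s\phi^0_s$, and disjoint intervals $J$ use disjoint sets of tiles. Apply (3.1) with random signs, for each length of $J$, to get
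$$\sum_J\|W_J\|_2^2\lesssim\log Z\cdot\lambda^2|\mathcal F|.\tag{3.8}$$
This proves the case $Y=1$.

**Step 4: restriction.** For finite $k$, the set $\{\sigma_{i'}=k\}\subset U$ is a union of atoms $I$ of $\mathcal G_k$. On such an atom, $X_J\cap I=I\cap\{u_k\ne0\}$. Also $W_J$ agrees on $I$ with an exponential sum $g$ that has at most $n'$ terms and satisfies $\|g\|_{L^\infty(\mathbb R)}\le Z^{25}$.

Let $\ell=Z^{-80}|I|$. Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\chi\subset[-1/2,1/2]$. Apply the restriction hypothesis to $g\,\chi((\cdot-x)/\ell)$ on the interval of length $\ell$ centred at $x$, and integrate over $x\in I$. This gives
$$\int_{X_J\cap I}|W_J|^2\lesssim\Gamma\sqrt{n'}\Big(\int_I|W_J|^2+Z^{50}\ell\Big).$$
Summed over $I$ and $J$, the terms $Z^{50}\ell$ total $O(Z^{-10}|U|)\lesssim\lambda^2|\mathcal F|$. Now (3.7) and (3.8) give (3.3) with $Y=\Gamma n^{1/2}$. ∎

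*Proof of Proposition 3.* For a $\lambda$-forest, take the least admissible $n\ge1$ in Lemma 4. It is attained on some dyadic interval $I$. Apply the lemma to the trees with $I_T\subset I$. If $u$ has density $m$, we obtain
$$\lambda^2n\lesssim(\log Z)^C\,Ym.\tag{3.9}$$

Taking $Y=m=1$ shows that $\lambda\lesssim1$ and $n,Z\lesssim\lambda^{-3}$. So (3.3) gives
$$N_j(\lambda)\lesssim\lambda^{-2}\log^C(2+1/\lambda)\|u^j\|_2^2\lesssim\lambda^{-5/2}.$$
Each term of (3.2) is therefore $O((\lambda_1\lambda_2\lambda_3)^{1/6})$. Taking $Y=1$ in (3.9) gives $\lambda\lesssim m^{1/3}$, and (i) follows.

For (ii), the terms with some $\lambda_j<\delta$ total $O(\delta^{1/6})$. For $\lambda\ge\delta$ we have $Z^{200}\le\delta^{-C_*}$, so $Y=\Gamma n^{1/2}$ is allowed for $u=a,b$. Then (3.9) gives $n^{1/2}\lesssim\log^C(1/\delta)\,\Gamma m\lambda^{-2}$, and (3.3) gives
$$N_j(\lambda)\lesssim\log^C(1/\delta)\,(\Gamma m)^2\lambda^{-4}\qquad(j=1,2).$$
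Use $\min_jN_j\le N_1^{1/4}N_2^{1/4}N_3^{1/2}$ in the remaining $O(\log^3(1/\delta))$ terms. ∎

## 4. Spread sets

From now on $R$ exceeds a large constant. For finite $\Theta\subset\mathbb R$ put
$$|x|_{\Theta,\ell}=\max\Big(|x|/\ell,\ \max_{\theta\in\Theta}\|\theta x\|_{\mathbb R/\mathbb Z}\Big),\qquad B_\ell(\Theta,\rho)=\{x:|x|_{\Theta,\ell}\le\rho\}.$$
The pigeonhole principle gives $|B_\ell(\Theta,\rho)|\ge\rho^{\#\Theta+1}\ell$ for $\rho\le1$.

An **$R$-cell at scale $\ell$** is a compact set $P$ of diameter at most $\ell$, together with a set $\Theta_P$ of at most $R$ frequencies, such that
$$|P|\ge e^{-R}\ell\quad\text{and}\quad|P^+|\le2|P|,\qquad\text{where }P^+=P+B_\ell(\Theta_P,e^{-R}).$$
Closed intervals of length $\ell$ are cells. If $\#\Theta\le R$, then $B_\ell(\Theta,e^{-R})$ contains an $R^3$-cell. Indeed, the measures of $B_\ell(\Theta,je^{-2R})$, $1\le j\le5R^2$, cannot double at every step.

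A set $A$ is **$(R,\tau)$-spread at scale $\ell$** if $|A\cap P|\le\tau|P|$ for every $R$-cell $P$ at scale $\ell$. This property passes to subsets, translates and smaller $R$, and it is covariant under dilations. It implies $(R/2,\tau)$-spreadness at all scales in $[e^{-R/2}\ell,\ell]$.

A function $\omega\ge0$ is **$R$-smooth at scale $\ell$** if $|\omega(x+w)-\omega(x)|\le e^R|w|_{\Theta,\ell}$ for some $\Theta$ with $\#\Theta\le R$. If in addition $A$ is $(R^4,\tau)$-spread at scale $\ell$ and $|I|\ge\ell$, then
$$\int_{A\cap I}\omega\le\tau\int_{3I}\omega+e^{-3R}|I|.\tag{4.1}$$
To see this, average the translates of $\omega$ over a cell contained in $B_\ell(\Theta,e^{-4R})$.

The next two lemmas are real-variable forms of the arguments of [CS, S, SS] and [KM].

**Lemma 5.** *Let $X\subset[-1,1]$ with $|X|\ge e^{-R}$, and let $S$ be measurable. Put $\pi(t)=\Pr_{u,u'\in X}(u-u'+t\in S)$. Then $|\pi(t)-\pi(0)|\le1/4$ on some $B_1(\Theta,e^{-R^5})$ with $\#\Theta\le R^5$.*

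*Proof.* Replace $S$ by $S\cap[-3,3]$ and work on $\mathbb R/10\mathbb Z$ with Haar probability measure. Write $\mu_X$ for the normalized indicator of $X$. Put $g(t)=\mathbb E_{u\in X}1_S(t+u)$, $m=\lceil R\rceil$, $\eta=1/(160m)$ and $k=\lceil Cm/\eta^2\rceil$.

By the Marcinkiewicz–Zygmund inequality, at least half of the tuples in $X^k$ satisfy
$$\Big\|\frac1k\sum_i1_S(\cdot+u_i)-g\Big\|_m\le\eta.$$
By Fubini, some tuple has its diagonal translate by $t$ among these for every $t$ in a set $T$ of measure at least $e^{-CR^4}$.

For $t,t'\in T$ we get $\|g(\cdot+t-t')-g\|_m\le2\eta$. Hölder's inequality then gives $\|\pi(\cdot+t-t')-\pi\|_\infty\le10\eta$. So $\nu=(\mu_T*\mu_{-T})^{*m}$ satisfies $\|\pi*\nu-\pi\|_\infty\le1/16$.

We have $\sum|\hat\pi|\le\sum|\hat\mu_X|^2\le10e^R$. The frequencies with $|\hat\mu_T|<1/2$ therefore contribute at most $10e^R4^{-m}$ to $\pi*\nu$. Chang's lemma [Ch] says that the other frequencies lie in the $\{0,\pm1\}$-span of a set $\Theta$ of $O(\log(2/|T|))=O(R^4)$ frequencies. Their contribution varies by $O(e^RR^4e^{-R^5})$ on the stated Bohr set. ∎

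**Lemma 6.** *Let $\omega$ be a probability density on $[-1,1]$ that is $R$-smooth at scale $1$. Let $A$ be $(R^{45},\tau)$-spread at scale $1$, with $e^{-R}\le\tau\le1$. In every square of side $2$,*
$$\Phi(s,s'):=\int1_A(s+w)1_A(s'+w)\,\omega(w)\,dw\le50\tau^2$$
*outside a set of measure $16e^{-R}$.*

*Proof.* Let $B=B_1(\Theta,e^{-4R})$, with $\Theta$ from the smoothness of $\omega$, and let $m=\lceil R\rceil$. Choose $w_1,\dots,w_m$ independently with density $\omega$. Put $X_s=\{u\in B:s+u+w_i\in A\text{ for all }i\}$. Then
$$\mathbb E|X_s||X_{s'}|=\iint_{B^2}\Phi(s+u,s'+u')^m\,du\,du'.\tag{4.2}$$
We claim that $M:=\mathbb E|X_s|^2\le(18\tau^2)^m|B|^2$ for every $s$.

Suppose not. Put $\Psi(t)=\Phi(s+t,s)$ and $S=\{\Psi>8\tau^2\}$. Smoothness gives $|\Phi(s+u,s+u')-\Psi(u-u')|\le\tau^2$ for $u,u'\in B$. So the measure $b$ of $\{(u,u')\in X_s^2:u-u'\notin S\}$ satisfies
$$\mathbb Eb\le(9\tau^2)^m|B|^2\le M/8.$$
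Some outcome therefore has $|X_s|^2-4b\ge M/2$. For this set $X=X_s$ we have $|X|\ge e^{-R^3}$ and $\pi(0)\ge3/4$.

Lemma 5, with $R^3$ in place of $R$, gives an $R^{45}$-cell on which $\pi\ge1/2$. Hence $S$ fills at least half of some translate of that cell, and the mean of $\Psi$ there is at least $4\tau^2$. But spreadness and (4.1) bound this mean by
$$\tau\int1_A(s+w)\,\omega(w)\,dw\le2\tau^2.$$
This contradiction proves the claim.

By Cauchy–Schwarz, (4.2) is at most $(18\tau^2)^m|B|^2$. Integrating over the concentric square of side $4$ shows that $\iint\Phi^m\le16(18\tau^2)^m$ on the given square. Apply Markov's inequality. ∎

Now fix $\Theta$ with $\#\Theta\le2R$, and put $\rho_0=e^{-2R}$. A **$(\rho,\ell)$-box** is a set
$$\{x\in I:\|\theta x-z_\theta\|_{\mathbb R/\mathbb Z}\le\rho\text{ for all }\theta\in\Theta\},\qquad|I|=\ell,$$
with arbitrary real numbers $z_\theta$. Define
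$$\gamma(\rho,\ell)=\sup\frac{\|\hat v\|_4^2}{\ell^{1/2}\|v\|_2^2},$$
where $v\ne0$ is supported in such a box. Since $\|\hat v\|_4^2=\|v*v\|_2$, the numerator does not decrease when $v$ is replaced by a majorant of $|v|$.

For $\rho\ge\rho_0$ we have $e^{-5R^2}\le\gamma(\rho,\ell)\le1$. The upper bound is Young's inequality. For the lower bound, test on the indicator of a box of measure at least $\rho_0^{2R}\ell$.

Suppose $v$ is supported in a $(\rho,\ell)$-box, and also in $M$ intervals of a partition of $\mathbb R$ into intervals of length $\ell'$. Its pieces satisfy $\|v_i*v_j\|_2\le\gamma(\rho,\ell')\sqrt{\ell'}\,\|v_i\|_2\|v_j\|_2$. Group the convolutions by $i+j$. The groups overlap at most twice, so Young's inequality for sequences gives
$$\|\hat v\|_4^2\le\gamma(\rho,\ell')(2M\ell')^{1/2}\|v\|_2^2.\tag{4.3}$$
In particular,
$$\gamma(\rho,\ell)\le2\gamma(\rho,\ell')\qquad(\ell'\le\ell).\tag{4.4}$$

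Let $\mu$ be the probability density proportional to $(\rho_0/4-|x|_{\Theta,1})_+$. It is bounded by $e^{5R^2}$ and is $5R^2$-smooth at scale $1$. For $v\ge0$ put
$$v^\square(x)=\Big(\mathbb E_{u,u'}\big(\mathbb E_w\,v(x+u+w)v(x+u'+w)\big)^2\Big)^{1/4},$$
where all variables are independent with density $\mu$. Then
$$\|\hat v\|_4\le\|\widehat{v^\square}\|_4,\qquad(v^\square)^2\le v^2*\mu*\mu.\tag{4.5}$$
The second inequality is Cauchy–Schwarz. For the first, write $\|\hat v\|_4^4=\int_{x_1+x_2=x_3+x_4}\prod v(x_i)$. Shift the variables by $(u+w,\ u'+w',\ u+w',\ u'+w)$, average, and apply Cauchy–Schwarz twice.

**Lemma 7.** *Let $A$ lie in a $(\rho,\ell)$-box with $\rho\ge\rho_0$. Suppose $A$ is $(R^{225},\tau)$-spread at scale $\ell$, with $e^{-R}\le\tau\le1$. If $1\le n\le e^{R^4}$ and $|\operatorname{supp}\hat g|\le n/\ell$, then*
$$\int_A|g|^2\lesssim\tau\,\gamma(\rho+\rho_0/2,\ell)\,n^{1/2}\|g\|_2^2.$$

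*Proof.* Rescale to $\ell=1$ and write $\gamma=\gamma(\rho+\rho_0/2,1)$. Normalize $v=|g|1_A$ so that $\|v\|_2=1$. We may assume $\tau\gamma\|g\|_2^2\le1$. Then $\|v\|_\infty^2\le n\|g\|_2^2\le e^{2R^4}$.

Fix $x$, and put
$$W(w)=1+\mathbb E_uv(x+u+w)^2,\qquad\overline W=\mathbb E_wW=1+v^2*\mu*\mu(x).$$
The probability density $\omega=W\mu/\overline W$ is $R^5$-smooth at scale $1$. Let $\Phi$ be the corresponding function in Lemma 6. Cauchy–Schwarz gives
$$\big(\mathbb E_wv(x+u+w)v(x+u'+w)\big)^2\le\overline W\,\Phi(x+u,x+u')\,\mathbb E_w\frac{v(x+u+w)^2v(x+u'+w)^2}{W(w)}.$$
Average in $u,u'$ and apply Lemma 6 with $R^5$ in place of $R$:
$$v^\square(x)^4\le50\tau^2\overline W^2+16e^{-R^5}\,\overline W\,\|\mu\|_\infty^2\|v\|_\infty^4\lesssim\tau^2\overline W^2.$$

The function $v^\square$ is supported in a $(\rho+\rho_0/2,2)$-box, so $\|v^\square\|_2^2\lesssim\tau$. By (4.4) and (4.5), $\|\hat v\|_4^2\lesssim\tau\gamma$. Finally,
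$$1=\langle g1_A,g\rangle\le\|\hat v\|_4\|\hat g\|_{4/3}\le\|\hat v\|_4\,n^{1/4}\|g\|_2.$$
Squaring finishes the proof. ∎

## 5. Localization to a pair of cells

Let $w_\ell(x)=\ell^{-1}(1+|x|/\ell)^{-2}$.

**Proposition 8.** *Let $P,P'$ be $R$-cells at scales $\ell_P,\ell_{P'}\ge2^{\max\mathcal K}$, and let $\tau,\tau'\in[e^{-R},1]$. Let $a,b$ be families supported in $A\subset P$ and $A'\subset P'$. Suppose that at each scale $2^k$, the set $\{a_k\ne0\}$ is $(R^{300},\tau)$-spread and $\{b_k\ne0\}$ is $(R^{300},\tau')$-spread. Put*
$$\nu=1_A+\tau1_{P^+},\qquad\nu^*=\sup_{\ell\le\ell_P}w_\ell*\nu,$$
*and define $\nu',\nu'^*$ likewise. Let $\Omega$ be measurable, and let $h$ be a family supported where the dyadic maximal function of $1_\Omega$ is at most $1/2$. Then*
$$\Big|\sum_k\Lambda_k(a_k,b_k,h_k)\Big|\lesssim R^C\int_{\Omega^c}\nu^*\nu'^*.$$

*Proof.* **Step 1: blocks of scales.** Define boxes using $\Theta=c_1^{-1}\Theta_P\cup c_2^{-1}\Theta_{P'}$. Put $\rho_j=j\rho_0$ for $1\le j\le\lceil6R^2\rceil$.

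By (4.4), $\gamma(\rho_j,\ell)$ is within a factor $2$ of the monotone function $\sup_{\ell'\ge\ell}\gamma(\rho_j,\ell')$, which takes values in $[e^{-5R^2},1]$. So $(0,\infty)$ splits into $O(R^4)$ intervals, on each of which every $\gamma(\rho_j,\cdot)$ varies by a factor of at most $4$.

Call $k$ *exceptional* if $2^k>e^{-2R}\min(\ell_P,\ell_{P'})$, or if $[e^{-2R^4}2^k,2^k]$ is not contained in one of these intervals. Make each exceptional $k$ a block by itself, and group the other $k$ by their interval. There are $O(R^8)$ blocks.

Fix a block, with largest length $\ell$ and smallest length $\ell_0$. We prove that for dyadic $Q$ of length $\ell$ and $x_0\in Q$,
$$\Big|\sum_{k\in\text{block}}\Lambda_k(a_k,b_k,h_k1_Q)\Big|\lesssim R^C\,\ell\,(w_\ell*\nu)(x_0)\,(w_\ell*\nu')(x_0).\tag{5.1}$$
If $h1_Q\ne0$, then $|Q\setminus\Omega|\ge\ell/2$. Averaging (5.1) over $x_0\in Q\setminus\Omega$ and summing then proves the proposition.

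**Step 2: the difference projection.** If $c_1y+c_2z\in Q$, then $|y-x_0|+|z-x_0|\lesssim\ell+|y-z|$. Hence
$$\ell^{-1}(1+|y-z|/\ell)^{-4}\lesssim\ell\,w_\ell(y-x_0)\,w_\ell(z-x_0).$$
The left side dominates the difference density $|K_{\vartheta\ell}(y-z)|$, up to a constant. This proves (5.1) for exceptional blocks.

If $y$ or $z$ lies outside $3Q$, then $|y-z|\gtrsim\ell$, and the left side even dominates $\sum_{2^k\le\ell}|K_{\vartheta2^k}(y-z)|$. So for the other blocks we may assume that $a,b$ are supported in $3Q$. Rescale so that $\ell=1$, and restrict all families to the block.

**Step 3: a nearly extremal weight.** By pigeonholing, choose $j$ with $\gamma(\rho_{j+1},1)\le e\,\gamma(\rho_j,1)$. Put $\gamma=\gamma(\rho_j,1)$. By Step 1 and (4.4),
$$\gamma(\rho_{j+1},\ell')\lesssim\gamma\qquad\text{for all }\ell'\ge e^{-2R^4}\ell_0.\tag{5.2}$$

Take $v\ge0$ supported in a $(\rho_j,1)$-box, with $\|v\|_2=1$ and $\|\hat v\|_4^2\ge\gamma/2$. Let $v_1$ be its restriction to the dyadic intervals of length $\ell_0$ on which the mean of $v^2$ exceeds $C'$. These intervals have total length at most $1/C'$. By (4.3) and (5.2), $\|\hat v_1\|_4^2\lesssim\gamma/\sqrt{C'}$.

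Fix a large constant $C'$ and put
$$\beta=\big((v-v_1)^2*\mu*\mu\big)^{1/2}.$$
This weight has the following properties.

1. $\|\beta*\beta\|_2\gtrsim\gamma$, by (4.5). Also $\beta*\beta\le\|\beta\|_2^2\le1$.
2. $\int_I\beta^2\lesssim|I|$ whenever $|I|\ge\ell_0$.
3. $\beta\le L_0:=e^{3R^2}$, and $\beta^2$ is $5R^2$-smooth at every scale at most $1$.
4. $\beta$ is supported in a $(\rho_j+\rho_0/2,2)$-box.

**Step 4: localization.** For $s,s'\in\mathbb R$ define the families
$$a^s_k(y)=\frac{a_k(y)\beta(c_1y-s)}{L_0},\qquad b^{s'}_k(z)=\frac{b_k(z)\beta(c_2z-s')}{L_0},$$
$$h^{s,s'}_k(x)=h_k(x)1_Q(x)\,(\beta*\beta)(x-s-s').$$
In $\Lambda_k$ we have $x=c_1y+c_2z$ exactly. Moreover $\iint\beta(u)\beta(u')(\beta*\beta)(u+u')\,du\,du'=\|\beta*\beta\|_2^2$. Therefore
$$\Lambda_k(a_k,b_k,h_k1_Q)=\frac{L_0^2}{\|\beta*\beta\|_2^2}\iint\Lambda_k(a^s_k,b^{s'}_k,h^{s,s'}_k)\,ds\,ds'.\tag{5.3}$$

By (4.1) and properties 2 and 3, the family $a^s$ has density $O(\tau L_0^{-2})$. It is supported in $3Q$, so also $\|a^s\|_2^2\lesssim\tau L_0^{-2}$.

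Suppose $e^{-R^4}2^k\le|I|\le2^k$. The set $c_1(I\cap\{a^s_k\ne0\})$ lies in a $(\rho_j+\rho_0/2,|c_1||I|)$-box, and it is $(R^{225},\tau)$-spread at scale $|c_1||I|$. By Lemma 7 and (5.2), $a^s$ has restriction constant $O(\tau\gamma)$ at precision $e^{R^4}$. The same statements hold for $b^{s'}$, with $\tau'$ in place of $\tau$.

Proposition 3(ii), with $\delta=e^{-R^3}$, now gives
$$\Big|\sum_k\Lambda_k(a^s_k,b^{s'}_k,h^{s,s'}_k)\Big|\lesssim R^CL_0^{-2}\tau\tau'\gamma\|\beta*\beta\|_2+e^{-R^3/6}\lesssim R^CL_0^{-2}\tau\tau'\|\beta*\beta\|_2^2.\tag{5.4}$$
The last step uses property 1 and $L_0^{-2}\tau\tau'\gamma^2\ge e^{-CR^2}$.

Fix $u_0$ with $\beta(u_0)\ne0$. If $a^s\ne0$, then $s=c_1y-u$ for some $y\in P\cap3Q$ and some $u$ with $\beta(u)\ne0$. By property 4, the choice of $\Theta$ and $\ell_P\ge e^{2R}$, we have $(u_0-u)/c_1\in B_{\ell_P}(\Theta_P,e^{-R})$. Hence $(s+u_0)/c_1\in P^+\cap CQ$. The same argument applies to $s'$.

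So (5.3) and (5.4) bound the left side of (5.1) by a constant times
$$R^C\cdot\tau|P^+\cap CQ|\cdot\tau'|P'^+\cap CQ|.$$
This proves (5.1). ∎

## 6. Proof of Proposition 2

Let $L=C+\log(1/(|F||G|))$ with $C$ large, and fix an integer $J>80/\epsilon$. In this section constants may depend on $J$. Put
$$\tau_j=e^{-20L(1-j/J)}\quad(0\le j\le J),\qquad R_0=20L,\qquad R_{i+1}=R_i^{300}\quad(0\le i<2J).$$
Every $R_i$ is at most $L^C$.

**Selection of cells.** For each pair $(i,j)$ run the following procedure, starting afresh from $F$. Go through $k\in\mathcal K$ in decreasing order. While the remaining set has density greater than $\tau_j$ in some $R_i$-cell $P$ at scale $\ell_P=2^k$, select $P$ and remove the part $A_P$ of the remaining set that lies in $P$.

Each removal has measure bounded below, so the procedure stops. Nothing is selected when $j=J$.

Let $\kappa_{ij}(y)$ be the stage $k$ at which $y$ is removed, or $\min\mathcal K-1$ if it is never removed. By construction,
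$$\{y\in F:\kappa_{ij}(y)<k\}\ \text{ is }(R_i,\tau_j)\text{-spread at scale }2^k.\tag{6.1}$$

**The exceptional set.** For a cell $P$ from run $(i,j)$, put $\nu_P=1_{A_P}+\tau_{j+1}1_{P^+}$ and define $\nu_P^*$ as in Proposition 8. The function $\nu_P$ is at most $2$ and is supported in an interval of length $2\ell_P$. It satisfies
$$e^{-2R_i}\ell_P\le\|\nu_P\|_1\le3e^{20L/J}|A_P|.$$
Use the Hardy–Littlewood weak $(1,1)$ inequality near that interval and the decay of $w_\ell$ away from it. This gives $\|\nu_P^*\|_1\lesssim R_i\|\nu_P\|_1$.

Let $V=\sum\nu_P^*$, summed over all cells of all runs. Within one run the sets $A_P$ are disjoint, so
$$\|V\|_1\lesssim L^Ce^{20L/J}|F|.\tag{6.2}$$
Do the same for $G$, obtaining $\kappa'_{ij}$ and $V'$.

Put $\Omega=\{V>4\|V\|_1\}$, so that $|\Omega|\le1/4$. Let $E'$ be the part of $E$ where the dyadic maximal function of $1_\Omega$ is at most $1/2$. Then $|E'|\ge1/2$, and $E'$ does not depend on $\vartheta$.

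**Low density.** By (6.1), the families $f1_{\{\kappa_{00}<k\}}$ and $g1_{\{\kappa'_{00}<k\}}$ have density $\tau_0$. By Proposition 3(i), we may replace $f$ and $g$ in $\Lambda_k$ by $f1_{\{\kappa_{00}\ge k\}}$ and $g1_{\{\kappa'_{00}\ge k\}}$. The total error is $O(\tau_0^{1/18})\lesssim|F||G|$.

**Types.** The *type* of $(y,k)$ is the set $\mathsf t=\{(i,j):\kappa_{ij}(y)\ge k\}$. Define types $\mathsf t'$ for $G$ in the same way. There are $O(1)$ types, and only those containing $(0,0)$ remain. Split both inputs by type and fix a pair $\mathsf t,\mathsf t'$.

The sequence
$$j_i=\max\{j:(i',j)\in\mathsf t\text{ for some }i'\le i\}$$
is nondecreasing, with values in $[0,J-1]$. So is the analogous sequence $j'_i$ for $\mathsf t'$. Hence some $i<2J$ has both $j_{i+1}=j_i=:j$ and $j'_{i+1}=j'_i=:j'$. In particular, $(i+1,j+1)\notin\mathsf t$.

Choose $i'\le i$ with $(i',j)\in\mathsf t$. The part of $f$ of type $\mathsf t$ at stage $k$ is
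$$\sum_Pf\,1_{A_P}\,1_{\{\kappa^-<k\le\kappa^+\}}.$$
Here $P$ ranges over the cells of run $(i',j)$, which are also $R_i$-cells. The function $\kappa^+$ is the minimum of the removal times indexed by $\mathsf t$, and $\kappa^-$ is the maximum of the others.

The term indexed by $P$ vanishes when $2^k>\ell_P$. It is the difference of the two families
$$f1_{A_P}1_{\{\kappa^-<k\}}\qquad\text{and}\qquad f1_{A_P}1_{\{\max(\kappa^-,\kappa^+)<k\}}.$$
Since $\kappa^-\ge\kappa_{i+1,j+1}$, (6.1) shows that their supports at stage $k$ are $(R_i^{300},\tau_{j+1})$-spread at scale $2^k$. Decompose $g$ in the same way, with $j'$ in place of $j$.

For each pair $P,P'$, restrict to the scales $2^k\le\min(\ell_P,\ell_{P'})$ and apply Proposition 8 with $R=R_i$. Viewing a cell as an $R_i$-cell only shrinks $P^+$, so the resulting majorants are at most $\nu_P^*$ and $\nu_{P'}^*$. Sum over cells and types. By (6.2), the total is at most a constant times
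$$L^C\int_{\Omega^c}VV'\le4L^C\|V\|_1\|V'\|_1\lesssim L^{C'}e^{40L/J}|F||G|\lesssim_\epsilon(|F||G|)^{1-\epsilon}.$$
This proves Proposition 2, and with it Theorem 1. ∎
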